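# Fractal tracer distributions without noise: the Kaplan–Yorke formula in stationary two-dimensional flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider passive tracers in a smooth, compressible velocity field on the two-dimensional torus. The field is statistically stationary and may be entirely deterministic. We prove that almost every chaotic tracer has well-defined Lyapunov exponents, and that at most times the local dimension of the particle distribution around it equals its Lyapunov dimension. No independence, mixing, genericity or uniform hyperbolicity is assumed. In particular, the Kaplan–Yorke formula holds for chaotic tracers in bounded stationary states of the Kuramoto–Sivashinsky equation, where it had been observed numerically.

## 1. Introduction

Particles floating on a fluid follow a surface velocity that is in general compressible, and they can gather on a fractal. Sommerer and Ott [1] measured its dimension and compared it with the Kaplan–Yorke formula [2]

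$$D_L=1+\frac{\lambda_1}{|\lambda_2|},\tag{1}$$

where $\lambda_1>0>\lambda_2$ are the Lyapunov exponents of the particle motion. Their flow was pulsed and could be modelled by random maps [3]. Hansen and Bohr [4] found numerical agreement with (1) in a flow with neither pulses nor noise, the rotated gradient of a solution of the Kuramoto–Sivashinsky (KS) equation.

The rigorous results known to us do not reach such a flow. Ledrappier and Young [5] proved the formula for independent random maps under a non-degeneracy condition on the noise. For independent maps with a smooth stationary density, the sample measures are Sinai–Ruelle–Bowen (SRB) measures [6,7]. For stationary sequences of maps there is a dimension theory of invariant measures [8,9], but it starts from a given measure and does not say which measure the tracers select. For a *single* $C^\infty$ surface diffeomorphism, Burguet [10] proved that almost every point with a positive exponent is governed by an SRB measure (see also [11]). Young's formula [12] then gives (1) for that measure. This covers time-periodic flows.

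Here we prove (1) for every smooth stationary flow on the torus whose derivatives have finite means (Theorem 3). The field may be chaotic, quasi-periodic, or random with arbitrary time correlations. The only dynamical hypothesis is that the tracers in question have a positive upper Lyapunov exponent. The conclusion concerns the actual particle distribution at time $t$, which is the quantity measured in [1,4]. The proof has two parts. Theorem 1 extends Burguet's result on the exponents from one map to any stationary sequence of maps. Theorem 2 computes the dimension and needs no stationarity.

Several ideas are borrowed. The cutting of curves is Yomdin's [13], with Burguet's control of distortion. The resulting entropy bound and the "full" times below correspond to [14] and to the geometric times of [10]. Lemma 3 is a form of Pesin's absolute continuity [15]. The averaging over successive magnifications is in the spirit of [16], and the two dimension bounds follow the ideas of [12,17]. The main new difficulty is that the future of the field must be followed exactly, while the hyperbolic structure depends on it only measurably.

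## 2. Advection of a 1D Line of Tracers

We scale the system to $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ and lift maps and curves to the plane when convenient. A sequence $f_0,f_1,\dots$ of diffeomorphisms is *bounded* if $\sup_n\|D(f_n^{\pm1})\|_{C^r}<\infty$ for every $r$. Put

$$T_{n,k}=f_{n+k-1}\circ\dots\circ f_n,\qquad T_k=T_{0,k},\qquad x_n=T_nx,$$

and fix $R\ge1$ with $\|D(f_n^{\pm1})\|\le e^R$. For $0<\delta\le1$ the torus is divided into $\lceil1/\delta\rceil^2$ equal squares, the *$\delta$-boxes*.

Fix $r\ge2$. A smooth curve $\gamma$ on $[0,1]$ is *tame* if $\gamma'\neq0$ and $|\gamma^{(j)}|\le\frac1{10}\min|\gamma'|$ for $2\le j\le r$. Its *size* is $\max|\gamma'|$. A restriction to a subinterval is always reparametrized affinely by $[0,1]$, which preserves tameness. A tame curve satisfies

$$\max|\gamma'|\le\tfrac{11}{10}\min|\gamma'|,\qquad |\gamma(s)-\gamma(s')|\ge\tfrac9{10}|s-s'|\min|\gamma'|.\tag{2}$$

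**Lemma 1.** *Let $g$ be a diffeomorphism with $\|D(g^{\pm1})\|\le\Lambda$, where $\Lambda\ge e$. Let $\rho$ be small enough, depending only on $r$ and $\|Dg\|_{C^{r-1}}$. For every tame $\gamma$ of size at most $\rho$, the interval $[0,1]$ can be cut into at most $C_r\Lambda^{2/(r-1)}\log\Lambda$ intervals on each of which $g\circ\gamma$ is tame.*

*Proof.* Let $w=(g\circ\gamma)'$ and $u=\min|\gamma'|$, so that $u/\Lambda\le|w|\le2\Lambda u$. By the chain rule $w^{(r-1)}=Dg(\gamma)\gamma^{(r)}+O(u^2)$. Hence $|w^{(r-1)}|\le\Lambda u$ when $\rho$ is small.

Cut $[0,1]$ into $\lceil(100\Lambda^2)^{1/(r-1)}\rceil$ equal parts. On each part, rescale the argument of $w$ and let $q$ be its Taylor polynomial of degree $r-2$. Then

$$|(w-q)^{(j)}|\le \frac u{100\Lambda}\le\frac{\min|w|}{100},\qquad 0\le j\le r-1.$$

Unless $|q|$ is constant, cut again wherever $|q|/u$ is an integer power of $2$. This makes at most $C_r\log\Lambda$ cuts in each part, because $|q|^2$ is a polynomial and $1/(2\Lambda)\le|q|/u\le3\Lambda$.

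On each new interval $\max|q|\le2\min|q|$. Norms on polynomials of bounded degree are equivalent, so after rescaling $|w^{(j)}|\le C_r\min|w|$ for $1\le j\le r-1$. A last cut into $\lceil10C_r\rceil$ equal parts gives tameness. ∎

Given $\eta>0$, choose $r$ with $2R/(r-1)<\eta$. Take any sufficiently large integer $L$ and put $\Lambda=e^{RL}$. Then $e^{\eta L}\ge5$, and Lemma 1 produces at most $e^{\eta L}$ intervals. Let $\rho\le1/(10\Lambda)$ be the reciprocal of an integer, small enough for all the maps $T_{n,L}$.

Take a horizontal circle and cut it into intervals of length $\rho$, forming generation $0$. Suppose that $T_{(k-1)L}$ is tame and of size at most $\rho$ on each interval of generation $k-1$. Generation $k$ is made by two cuts:

1. Cut by Lemma 1, so that $T_{kL}$ is tame on each piece.
2. Cut each piece into $m_k=\lceil\text{size}/\rho\rceil\le2\Lambda$ equal parts.

Let $I_k=I_k(x)$ be the interval of generation $k$ containing $x$. Let $\gamma_k$ be the curve $T_{kL}|_{I_k}$, and let $s_k\in[0,1]$ be the parameter of $x$ on it.

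We call $k$ a *full time* for $x$ if $m_k\ge2$. By (2), at a full time $\gamma_k$ belongs to the $C^1$-compact set

$$\mathcal C_\rho=\{\gamma:[0,1]\to\mathbb T^2:\ \rho/3\le|\gamma'|\le\rho,\ \operatorname{Lip}\gamma'\le\rho/10\}.$$

Suppose $j<j'$ are full times and $(j,j']$ contains $q$ full times. Since $|\gamma_k'(s_k)|=|I_k|\,|DT_{kL}(x)e_1|$,

$$|I_{j'}|\le2^{-q}|I_j|,\qquad |DT_{jL,(j'-j)L}\,\gamma_j'(s_j)|\ge\tfrac13\,2^q\,|\gamma_j'(s_j)|.\tag{3}$$

**Lemma 2.**

*(a) For any $\rho$-boxes $Q_1,\dots,Q_k$ and any real $\chi$, the points of $\mathbb T^2$ with $x_{jL}\in Q_j$ for $1\le j\le k$ and $\|DT_{kL}(x)\|\ge2e^{\chi kL}$ have area at most $2e^{-(\chi-2\eta)kL}$.*

*(b) For almost every $x$ on the circle with $\limsup\frac1n\log|DT_n(x)e_1|>2\eta$, the full times have positive upper density.*

*(c) Let $(z_j)$ be a fixed sequence in a compact metric space $Z$. For almost every $x$ on the circle, every weak limit of*

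$$\Pi_k=\frac1k\sum_{j\le k,\ j\text{ full}}\delta_{(z_j,\gamma_j,s_j)}$$

*is a product $\Pi\otimes ds$, where $\Pi$ is a measure on $Z\times\mathcal C_\rho$.*

*Proof.* (a) After the first cut the image curve has length at most $1/10$. By (2), at most five of its $m_k$ parts meet a given $\rho$-box. So at most $\rho^{-1}(5e^{\eta L})^k$ intervals of generation $k$ contain a point with the given itinerary. An interval containing a point with $|DT_{kL}e_1|\ge e^{\chi kL}$ has length at most $\rho e^{-\chi kL}$. Integrate over the horizontal circles, and repeat with vertical circles and $e_2$.

(b) Write $|I_j|/|I_{j-1}|=b_j/m_j$, where $b_j$ is the length ratio in the first cut. The mean of $1/b_j$ over $I_{j-1}$ is the number of pieces in that cut. Hence $\prod_{j\le k}b_j^{-1}$ has mean at most $e^{\eta kL}$. By Borel–Cantelli, it is almost surely at most $e^{2\eta kL}$ for large $k$. The claim follows from

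$$|DT_{kL}e_1|\le\rho/|I_k|\le e^{2\eta kL}(2\Lambda)^{\#\{\text{full times}\,\le k\}}.$$

(c) Let $\phi$ be continuous on $Z\times\mathcal C_\rho$, and let $\psi$ be a polynomial with zero mean on $[0,1]$. Let $X_i$ be the value of $\phi(z_k,\gamma_k)\psi(s_k)$ at the $i$th full time $k$, or $0$ if there is no such time.

For $i<l$, consider an interval $I_k$ for which $k$ is the $l$th full time. On it $X_l$ has mean zero, while $X_i$ oscillates by $O(2^{i-l})$, by (3). Thus $\int X_iX_l\,dx=O(2^{i-l})$, and $\int(\sum_{i\le J}X_i)^2dx=O(J)$.

Borel–Cantelli along the squares, together with boundedness, gives $J^{-1}\sum_{i\le J}X_i\to0$ almost everywhere. Now use countable dense families of $\phi$ and $\psi$. ∎

## 3. Advection by the 2D Kuramoto–Sivashinsky Equation and Other Stationary Fields

### 3.1 Choice of velocity field

The field studied in [4] is

$$v=a\,\mathbf B_\theta\nabla h,\qquad h_t=-\nabla^4h-\nabla^2h+|\nabla h|^2,\tag{4}$$

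where $a$ is a constant and $\mathbf B_\theta$ is a rotation through the angle $\theta$. We allow any field $v(t,\cdot)$ that depends continuously on $t\geq0$ in $C^\infty$, has a law invariant under time shifts, and satisfies

$$\mathbb E\,\|v(0,\cdot)\|_{C^r}<\infty\quad\text{for every }r.\tag{5}$$

We call such a field *stationary*. For a deterministic equation, the law is simply an invariant measure of that equation. Section 3.4 reduces these flows to bounded sequences of maps, so we treat maps first.

Let $\lambda_1^{n,k}(x)\ge\lambda_2^{n,k}(x)$ be the finite-time exponents, that is, $1/k$ times the logarithms of the singular values of $DT_{n,k}(x_n)$. A tracer $x$ is *regular*, with exponents $\lambda_1(x)\ge\lambda_2(x)$, if for $i=1,2$

$$\lim_{k\to\infty}\lambda_i^{0,k}(x)=\lambda_i(x),\qquad \lim_{k\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n<N}|\lambda_i^{n,k}(x)-\lambda_i(x)|=0.\tag{6}$$

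The second condition says that most long time windows give the same exponents as the whole trajectory. Regularity is unaffected by dropping finitely many initial maps.

We use Oseledets' theorem in two forms [18].

- For a measure-preserving system with a bounded, boundedly invertible matrix cocycle, the first limits in (6) exist almost everywhere.
- Whenever these limits exist, $\frac1n\log|DT_n(x)e|$ converges for every $e\ne0$. The limit is $\lambda_1$, except on one line, where it is $\lambda_2$.

### 3.2 Particle trajectories

Fix constants $M_r$, and let $\mathcal K$ be the compact set of diffeomorphisms with $\|D(f^{\pm1})\|_{C^r}\le M_r$ for all $r$. Let $\sigma$ be the shift on $\Omega=\mathcal K^{\mathbb N}$. For $\omega=(f_n)$ put $F(\omega,x)=(\sigma\omega,f_0x)$.

For any $F$-invariant probability measure, almost every $(\omega,x)$ is regular. Indeed, by Birkhoff's theorem the time average in (6) is a conditional expectation of $|\lambda_i^{0,k}-\lambda_i|$, and this tends to zero by dominated convergence. The difficulty is that area is not invariant. The next lemma transfers regularity from one curve to all nearby curves.

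**Lemma 3.** *Let $\omega=(f_n)\in\Omega$, $\gamma\in\mathcal C_\rho$ with $\rho\le1/10$, and $\alpha>0$. Suppose that, for a set of $s$ of positive measure, $\gamma(s)$ is regular and the vector $\gamma'(s)$ has a positive exponent. Then there are $c>0$ and a neighbourhood $U$ of $\gamma$ in $\mathcal C_\rho$ with the following property.*

*(P) If $\tilde\gamma\in U$ and the diffeomorphisms $\tilde f_n$ satisfy $\|\tilde f_n-f_n\|_{C^1}\le ce^{-\alpha n}$ for all $n$, then the parameters $s$ at which $\tilde\gamma(s)$ is regular for $(\tilde f_n)$ have measure at least $c$.*

*Proof.* We use the maximum norm on $\mathbb R^2$, and $|K|$ denotes outer measure.

*Charts.* Take $s$ as in the hypothesis, and put $x_n=T_n\gamma(s)$. Choose a basis $(\gamma'(s),e)$ whose exponents $\lambda>0$ and $\lambda'$ are $\lambda_1,\lambda_2$ in some order. Let $C_n$ be the matrix with columns $e^{-n\lambda}DT_n\gamma'(s)$ and $e^{-n\lambda'}DT_ne$. Its columns and its determinant have exponential growth rate zero, so $\frac1n\log\|C_n^{\pm1}\|\to0$.

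In the coordinates $\xi=C_n^{-1}(y-x_n)$, the map $f_n$ becomes a map $G_n$ with

$$G_n(0)=0,\qquad DG_n(0)=\Delta=\operatorname{diag}(e^\lambda,e^{\lambda'}).$$

The parameters in the hypothesis are covered, up to the endpoints, by countably many sets $K$ of the following kind. There are constants $0<\kappa\le1\le\ell$ such that on $K$

$$\lambda\ge\kappa,\qquad\|C_n^{\pm1}\|\le\ell e^{\zeta n},\qquad\text{where }\zeta=\min(\kappa,\alpha)/100.$$

Either $\lambda'\ge0$ throughout $K$, or $\lambda'\le-\kappa$ throughout $K$. Finally, $K$ lies in a compact subinterval of $(0,1)$ of length at most $1/(2\ell)$.

For $s\in K$,

$$\big|C_0^{-1}(\gamma(s')-\gamma(s))-(s'-s,0)\big|\le\ell|s'-s|^2.\tag{7}$$

So for $s'\in K$ this chord has norm at least $|s-s'|/2$ and lies in the cone $V=\{|\xi^2|\le|\xi^1|\}$.

Put $\delta=\kappa/100$ and $\delta_n=\delta(1-e^{-\zeta})e^{-\zeta n}$, so that $\sum\delta_n=\delta$. The Lipschitz constants of $D(G_n^{\pm1})$ are $O(e^{3\zeta n})$, uniformly on $K$. We can therefore choose $r_0\le1/(10\ell)$ such that

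$$\|D(G_n^{\pm1})-\Delta^{\pm1}\|\le\delta_n/2\quad\text{on }S_n=\{|\xi|\le r_n\},\qquad r_n=r_0e^{-4\zeta n}.$$

If two orbits lie in $S_j$ for all $j<n$, their difference is multiplied by a matrix

$$A_n=(\Delta+E_{n-1})\cdots(\Delta+E_0),\qquad\|E_j\|\le\delta_j.$$

When $\lambda'\le\kappa/2$, each factor preserves $V$, and

$$\|A_n\|\le2e^{n\lambda},\qquad|A_nd|\ge\tfrac12e^{n\lambda}|d|\quad(d\in V).\tag{8}$$

When $\lambda'>\kappa/2$, we have $|A_nd|\ge\frac12e^{n\kappa/2}|d|$ for all $d$.

*Sets with $\lambda'\ge0$ are null.* Let $s,s'\in K$, and suppose that $T_n\gamma(s)$ and $T_n\gamma(s')$ are within $r_n/(2\ell e^{\zeta n})$ of each other on the torus. Then a lift of $T_n\gamma(s')$ has a coordinate $|\xi_n|\le r_n/2$ in the chart of $s$. Since $\|\Delta^{-1}\|\le1$, backward induction gives $|\xi_j|\le r_n\le r_j$ for all $j\le n$.

As $\ell r_0\le1/10$, the point $\xi_0$ is the chord in (7). The forward estimates now give $|s-s'|\le4r_0e^{-\kappa n/2}$. The torus is covered by $O(e^{10\zeta n})$ squares of the required diameter. Hence $|K|=O(e^{(10\zeta-\kappa/2)n})\to0$.

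*Shadowing.* We may therefore fix $K$ with $|K|>0$ and $\lambda'\le-\kappa$. Let

$$S_n'=\{|\xi|\le r_n'\},\qquad r_n'=r_0'e^{-6\zeta n},$$

where $r_0'\le r_0/(8\ell^2)$ and $2r_0'$ is less than the distance from $K$ to $\{0,1\}$. Let $\tilde G_n$ represent $\tilde f_n$ in the same charts. Since $\alpha\ge100\zeta$, a small $c$ ensures

$$\|D\tilde G_n-\Delta\|\le\delta_n\ \text{ on }S_n,\qquad|\tilde G_n(\xi)-\Delta\xi|\le\delta r_n'\ \text{ on }S_n'.$$

Thus (8) applies to $\tilde G$-orbits as well.

Say that an arc *crosses* $S_n'$ if it lies in this square and joins its two vertical sides. We have $e^{-\kappa}+\delta\le e^{-6\zeta}$ and $e^\kappa-\delta\ge1$. So the image under $\tilde G_n$ of a crossing arc contains an arc crossing $S_{n+1}'$.

Let $U$ be defined by $\|\tilde\gamma-\gamma\|_{C^0}<r_0'/(4\ell)$. By (7), each $\tilde\gamma\in U$ contains an arc crossing $S_0'$, in the chart of every $s\in K$. Nested intervals give a parameter $\pi(s)$ such that the $\tilde G$-orbit of $\tilde\gamma(\pi(s))$ stays in $S_n'$ for all $n$.

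This point is regular for $(\tilde f_n)$. The derivative along its orbit is $C_nA_nC_0^{-1}$. By (8), and because $E_j\to0$, its norm and determinant have growth rates $\lambda$ and $\lambda+\lambda'$. The second condition in (6) is inherited from $\gamma(s)$, since the two orbits and the two sequences of maps are asymptotic.

*Measure of the shadowing set.* Take $s\ne s'$ in $K$ and work in the chart of $s$. Let $p_j$ be the $G$-orbit of $\gamma(s')$. Let $y_j$ and $y_j'$ be the $\tilde G$-orbits of $\tilde\gamma(\pi(s))$ and $\tilde\gamma(\pi(s'))$. Using the chart of $s'$ for the second inequality,

$$|y_j|\le r_j/8,\qquad|y_j'-p_j|\le\ell^2e^{2\zeta j}r_j'\le r_j/8.$$

By (8) there is a first $n$ with $|p_n|>r_n/2$. Before that time all three orbits lie in $S_j$. Hence

$$2e^{n\lambda}|y_0'-y_0|\ge|y_n'-y_n|\ge\tfrac12|p_n|\ge\tfrac18e^{n\lambda}|s-s'|.$$

Also $|y_0'-y_0|\le\ell|\pi(s)-\pi(s')|$. Therefore $|\pi(s)-\pi(s')|\ge|s-s'|/(16\ell)$, and $|\pi(K)|\ge|K|/(16\ell)$. Decreasing $c$ if necessary gives (P). ∎

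**Theorem 1.** *Let $P$ be any shift-invariant probability measure on $\Omega$. For $P$-almost every $\omega=(f_n)$ the following holds. Let $(\tilde f_n)$ be $\omega$ itself, or any bounded sequence with $\|\tilde f_n-f_n\|_{C^1}\to0$ exponentially, and let $\tilde T_n$ be its compositions. Then Lebesgue-almost every $x$ with*

$$\limsup_{n\to\infty}\tfrac1n\log\|D\tilde T_n(x)\|>0$$

*is regular for $(\tilde f_n)$.*

*Proof. Choice of $\omega$.* Enumerate the quadruples $(\rho_i,\alpha_i,c_i,U_i)$, where $1/\rho_i\ge10$ is an integer, $\alpha_i$ and $c_i$ are positive rationals, and $U_i$ belongs to a countable base of $\mathcal C_{\rho_i}$. Let $\Omega_i$ be the set of sequences for which (P) holds with these data. Its complement is a projection of a Borel set in a Polish space, so $\Omega_i$ is universally measurable.

Choose decreasing open sets $O_{i,l}\supset\Omega_i$ with $P(O_{i,l}\setminus\Omega_i)\to0$ as $l\to\infty$. By Birkhoff's theorem, almost every $\omega$ satisfies, for all $i$,

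$$\lim_{l\to\infty}\lim_{N\to\infty}\frac1N\#\{n<N:\sigma^n\omega\in O_{i,l}\setminus\Omega_i\}=0.\tag{9}$$

Fix such an $\omega$, a sequence $(\tilde f_n)$, and a rational $\alpha>0$ smaller than its rate of convergence. By Fubini's theorem and the symmetry between $e_1$ and $e_2$, it suffices to fix $\eta>0$ and a horizontal circle, and to treat the points on it with $\limsup\frac1n\log|D\tilde T_ne_1|>2\eta$.

*A limit measure.* Apply Section 2 to $(\tilde f_n)$, with $z_j=\sigma^{jL}\omega$. Fix a point $x$ for which Lemma 2(b) and (c) hold. Along a subsequence, $\Pi_k\to\Pi\otimes ds$ with total mass $\beta>0$.

Along a further subsequence, the averages $\frac1{kL}\sum_{n=1}^{kL}\delta_{(\sigma^n\omega,\tilde T_nx)}$ converge to a measure $\nu$. It is $F$-invariant because $\tilde f_n-f_n\to0$. The image of $\Pi\otimes ds$ under $(\omega',\gamma,s)\mapsto(\omega',\gamma(s))$ is at most $L\nu$. So $\gamma(s)$ is regular for $\omega'$, for $\Pi\otimes ds$-almost every triple.

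*Expansion survives in the limit.* Let $M\ge4/\beta$ be an integer. Call a full time $j$ isolated if $(j,j+M]$ contains fewer than $\beta M/4$ full times. Any $M$ consecutive integers contain at most $\beta M/4+1\le\beta M/2$ isolated times.

By (3), every sufficiently late full time that is not isolated gives a triple in the closed set

$$\mathcal E_M=\Big\{(\omega',\gamma,s):\max_{1\le n\le ML}|DT_n^{\omega'}(\gamma(s))\gamma'(s)|\ge\tfrac14\,2^{\beta M/4}|\gamma'(s)|\Big\}.$$

Thus $(\Pi\otimes ds)(\mathcal E_M)\ge\beta/2$. The triples lying in infinitely many $\mathcal E_M$ also have measure at least $\beta/2$, and for these $\gamma'(s)$ has a positive exponent.

The hypothesis of Lemma 3 therefore holds on a set of pairs $(\omega',\gamma)$ of positive $\Pi$-measure. Hence $\Pi(\Omega_i\times U_i)>0$ for some $i$ with $\rho_i=\rho$ and $\alpha_i=\alpha$.

*Return to the trajectory.* The set $O_{i,l}\times U_i$ is open. Along our subsequence, the full times $j$ with $(\sigma^{jL}\omega,\gamma_j)\in O_{i,l}\times U_i$ therefore have lower density at least $\Pi(\Omega_i\times U_i)$. For large $l$, (9) shows that infinitely many of them satisfy $\sigma^{jL}\omega\in\Omega_i$.

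At all sufficiently late such times, (P) applies to $\gamma_j$ and the maps $(\tilde f_{jL+n})_{n\geq0}$. The regular points thus fill a fraction at least $c_i$ of $I_j(x)$, for infinitely many $j$. Since $|I_j(x)|\to0$, the point $x$ is not a density point of the irregular set on the circle. By the Lebesgue density theorem, almost every such $x$ is regular. ∎

### 3.3 Strange attractor

Release the tracers with any absolutely continuous probability distribution $\mu$. Let $p_n^\epsilon(x)$ be the fraction of all tracers that share an $\epsilon$-box with $x_n$ at time $n$.

Since $\int|\det DT_n|\,dx=1$, Borel–Cantelli gives $\lambda_1+\lambda_2\le0$ at almost every regular point. We define $D_L(x)\in(1,2]$ by (1) when $\lambda_1(x)>0$, and put $D_L(x)=0$ when $\lambda_1(x)<0$.

**Theorem 2.** *For any bounded sequence of maps, let $\Gamma$ be a measurable set of regular points with $\lambda_1\ne0$. Then*

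$$\lim_{\epsilon\to0}\limsup_{N\to\infty}\frac1N\sum_{n<N}\int_\Gamma\left|\frac{\log p_n^\epsilon(x)}{\log\epsilon}-D_L(x)\right|d\mu(x)=0.$$

*Proof.* For random variables with finitely many values, let $i(Y|Z)$ be minus the logarithm of the conditional probability of the observed value of $Y$. Its mean is the entropy $H(Y|Z)$. Pointwise, $i(Y)\le i(Z)+i(Y|Z)$.

Suppose that on an event $B$ the variable $Y$ takes at most $M$ values for each value of $Z$. Then the probability that $B$ occurs and $i(Y|Z)>\log M+u$ is at most $e^{-u}$. Hence

$$\mathbb E\big[1_B\,(i(Y|Z)-\log M)^+\big]\le1.\tag{10}$$

Fix $\kappa,\eta>0$. First let $x$ be distributed according to $\mu$ conditioned on a set $A\subset\Gamma$ of positive measure. Assume that on $A$ the density of $\mu$ is bounded and $|\lambda_i-a_i|<\eta$, where

$$\kappa\le|a_1|\le-a_2\le R.$$

Let $D$ be the Lyapunov dimension of $(a_1,a_2)$, and let $Y_n^\delta$ be the $\delta$-box containing $x_n$. Write $\langle X_n\rangle=\limsup_N\frac1N\sum_{n<N}\mathbb EX_n$.

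*One block of time.* Call $n$ bad for $x$ if $|\lambda_i^{n,L}(x)-a_i|>2\eta$ for some $i$. By (6), Fatou's lemma and bounded convergence, $\langle1_{\rm bad}\rangle\le\eta$ for all large $L$. Fix such an $L$, large enough for Section 2 and for absolute constants to be absorbed in $\eta L$.

There is $\delta_*\le\rho$ with the following property. For $\delta\le\delta_*$, the image of a $\delta$-box under $T_{n,L}$ lies in a rectangle whose sides are at most $C\delta$ times the singular values of the derivative at any chosen point of the box. The same holds for $T_{n,L}^{-1}$. This is Taylor's formula, the remainder being at most $e^{-RL}\delta$.

Let $|c|\le R$ and $\psi(c)=(a_1-c)^++(a_2-c)^+$. Given $Y_n^\delta$, the variable $Y_{n+L}^{\delta e^{cL}}$ takes at most $Ce^{(\psi(c)+4\eta)L}$ values on the event that $n$ is not bad. It takes at most $Ce^{4RL}$ values in any case. By (10),

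$$\Big\langle\big(i(Y_{n+L}^{\delta e^{cL}}\,|\,Y_n^\delta)-\psi(c)L\big)^+\Big\rangle\le9R\eta L.\tag{11}$$

When $n$ is not bad, the inverse map has derivative of norm at most $e^{(|a_2|+2\eta)L}$. The same argument gives

$$\Big\langle i(Y_n^{\delta e^{|a_2|L}}\,|\,Y_{n+L}^\delta)\Big\rangle\le9R\eta L.\tag{12}$$

Below, $O(1)$ is uniform in $\epsilon$.

*Upper bound.* Take $c=a_2$ if $a_1>0$, and $c=a_1$ if $a_1<0$. In both cases $\psi(c)/|c|=D$. Let $m$ be the largest integer with $\epsilon e^{|c|Lm}\le\delta_*$, so that $|c|Lm=\log(1/\epsilon)+O(1)$.

Start from the scale $\epsilon e^{|c|Lm}$, where the entropy is $O(1)$, and apply (11) over $m$ consecutive blocks. With $u_n=i(Y_n^\epsilon)/\log(1/\epsilon)-D$, we obtain

$$\limsup_{\epsilon\to0}\langle u_n^+\rangle\le9R\eta/\kappa.\tag{13}$$

If $a_1<0$, then $u_n\ge0$ and nothing more is needed.

*Lower bound.* Let $a_1>0$. Fix $0\le n_0<L$ and put $V_j=Y^\rho_{n_0+jL}$. The law of $x_{n_0}$ has bounded density, and $\|DT_{n_0,kL}\|\ge2e^{(a_1-\eta)kL}$ with probability tending to one. Conditioning on this event and using Lemma 2(a) gives

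$$H(V_1,\dots,V_k)\ge(a_1-3\eta)kL-o(k).$$

Split this word into consecutive windows of length $m$, and use subadditivity of entropy. Average over the $m$ offsets and over $n_0$. For each fixed $m$ this yields

$$\liminf_{N\to\infty}\frac1N\sum_{n<N}H(Y_n^\rho,Y_{n+L}^\rho,\dots,Y^\rho_{n+(m-1)L})\ge(a_1-3\eta)mL.\tag{14}$$

Let $m_1$ and $m_2$ be the largest integers with $\epsilon e^{a_1Lm_1}\le\delta_*$ and $\epsilon e^{|a_2|Lm_2}\le\delta_*$. Put $m=m_1+m_2$, so that

$$mL=\Big(\frac1{a_1}+\frac1{|a_2|}\Big)\log\frac1\epsilon+O(1).$$

Starting from $Y_n^\epsilon$, go $m_1$ blocks forward using (11) with $c=a_1$, for which $\psi(c)=0$. Go $m_2$ blocks backward using (12). All the scales met are at most $\rho$, so each box determines the corresponding $\rho$-box up to four choices. It follows that

$$\Big\langle i\big((Y^\rho_{n+jL})_{-m_2\le j<m_1}\,\big|\,Y_n^\epsilon\big)\Big\rangle\le10R\eta\,mL.$$

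Together with (14), this gives

$$\liminf_{N\to\infty}\frac1N\sum_{n<N}H(Y_n^\epsilon)\ge(a_1-13R\eta)mL.$$

Now $a_1(1/a_1+1/|a_2|)=D$ and $|u_n|=2u_n^+-u_n$. With (13) we conclude that

$$\limsup_{\epsilon\to0}\langle|u_n|\rangle\le44R\eta/\kappa.\tag{15}$$

*The whole distribution.* Let $p_A=e^{-i(Y_n^\epsilon)}$ be the conditional mass of the box, and $p=p_n^\epsilon$ its full mass. Then $p\ge\mu(A)p_A$ and $\mathbb E(p/p_A)\le1$. Hence $\mathbb E|\log(p/p_A)|\le1+\log(1/\mu(A))$, and (15) holds with $p$ in place of $p_A$.

Consider the part of $\Gamma$ where $|\lambda_1|\ge\kappa$ and the density of $\mu$ is at most $1/\kappa$. Up to a null set, it splits into finitely many sets $A$ as above. On these, $D_L-D\to0$ uniformly as $\eta\to0$. By (10), the remaining set $W$ contributes at most $4\mu(W)$ to the limit in the theorem. Let $\eta\to0$ and then $\kappa\to0$. ∎

The second condition in (6) cannot be dropped from Theorem 2. Let $g$ have a sink that attracts almost every point. For $k=1,2,\dots$, apply $g$, then $g^{-1}$, then the cat map, each $k$ times. The first limits in (6) exist and give $D_L=2$. Yet an initially uniform distribution spends two thirds of the time concentrated at the sink. Theorem 1 shows that stationarity excludes such behaviour.

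### 3.4 Results for the KS equation

We return to continuous time. Let $\Phi_t$ be the flow of the field, and define $p_t^\epsilon(x)$ as before. The set of *chaotic tracers* is

$$\Gamma=\Big\{x:\limsup_{t\to\infty}\tfrac1t\log\|D\Phi_t(x)\|>0\Big\}.$$

**Theorem 3.** *For almost every realization of a stationary field $v$, the following hold.*

*(i) For Lebesgue-almost every $x\in\Gamma$, both Lyapunov exponents exist as limits, and $0<\lambda_1(x)\le-\lambda_2(x)$.*

*(ii) For every absolutely continuous initial distribution $\mu$,*

$$\lim_{\epsilon\to0}\limsup_{T\to\infty}\frac1T\int_0^T\!\!\int_\Gamma\left|\frac{\log p_t^\epsilon(x)}{\log\epsilon}-1-\frac{\lambda_1(x)}{|\lambda_2(x)|}\right|d\mu(x)\,dt=0.$$

*Both statements also hold for every field $\tilde v$ with $\|\tilde v(t)-v(t)\|_{C^r}\le C_re^{-\alpha t}$ for some $\alpha>0$ and all $r$.*

*Proof.* We change the clock so that the maps become bounded. Let $\sigma_t$ be the time shift on fields, and put

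$$b(v)=1+\sum_rc_r\|v(0)\|_{C^r},\qquad c_r=\frac{2^{-r}}{1+\mathbb E\|v(0)\|_{C^r}},\qquad\tau(t)=\int_0^tb(\sigma_{t'}v)\,dt'.$$

By (5), $b$ is integrable. By Birkhoff's theorem, $\tau(t)/t$ almost surely has a limit in $[1,\infty)$.

Let $t(\tau)$ be the inverse function, and put $\hat\sigma_\tau v=\sigma_{t(\tau)}v$. For bounded measurable $\phi$, stationarity gives

$$\mathbb E[b\cdot\phi\circ\hat\sigma_s]=\frac1T\,\mathbb E\int_0^{\tau(T)}\phi(\hat\sigma_{s+u}v)\,du.$$

The right side differs from its value at $s=0$ by $O(1/T)$. So $\hat\sigma_s$ preserves the equivalent probability measure with density $b/\mathbb Eb$.

Under that measure, the flow maps $f_n$ from time $t(n)$ to time $t(n+1)$ form a stationary sequence. On each such interval $\int\|v\|_{C^r}\,dt\le1/c_r$. By Gronwall's inequality the $f_n$ lie in a fixed set $\mathcal K$. The maps of $\tilde v$ over the same intervals form a bounded sequence, and they approach $f_n$ exponentially in $C^1$.

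Theorems 1 and 2 now apply. The change of clock multiplies both exponents by the same positive number, which proves (i) and leaves $D_L$ unchanged.

For $t(n)\le t\le t(n+1)$, the $\epsilon$-boxes at times $t$ and $t(n)$ determine each other up to a bounded number of choices. Therefore $\int|\log p_t^\epsilon-\log p^\epsilon_{t(n)}|\,d\mu=O(1)$. Since $t(n+1)-t(n)\le1$ and $\tau(T)=O(T)$, the sum in Theorem 2 controls the time integral in (ii). ∎

The entropy used in measurements is $H_\epsilon(t)=-\sum_jp_j\log p_j=-\int\log p_t^\epsilon\,d\mu$, where the $p_j$ are the masses of the boxes. If almost all tracers are chaotic, (ii) gives

$$\lim_{\epsilon\to0}\limsup_{T\to\infty}\frac1T\int_0^T\left|\frac{H_\epsilon(t)}{\log(1/\epsilon)}-\int D_L\,d\mu\right|dt=0.\tag{16}$$

When the exponents are the same for all tracers, this says that the information dimension equals (1).

**Corollary.** *Fix the system size, $a$ and $\theta$. Take any invariant probability measure for the evolution of $\nabla h$ under the KS equation, carried by smooth solutions with $|\nabla h|\le M$. Then the conclusions of Theorem 3 hold for the field (4), for almost every such solution. They also hold for every solution whose gradient approaches that of such a solution exponentially in each $C^r$. In addition, Theorem 2 applies to every individual smooth solution with bounded gradient.*

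*Proof.* The gradient $u=\nabla h$ obeys $u_t=-(\nabla^4+\nabla^2)u+\nabla|u|^2$. For $0<t\le1$, the operator $e^{-t(\nabla^4+\nabla^2)}\nabla$ has norm $O(t^{-1/2})$ from $H^s$ to $H^{s+1}$. Also $\||u|^2\|_{H^s}\le C_sM\|u\|_{H^s}$.

Duhamel's formula and induction on the integer $s\geq0$ bound $\|u(t)\|_{H^s}$ for $t\ge s$ by a constant depending only on $s$, $M$ and the system size. Under an invariant measure the same bounds hold at $t=0$, which gives (5). For an individual solution they make the time-one flow maps a bounded sequence. ∎

Invariant measures of this kind arise by time averaging from any solution with bounded gradient. Since $\nabla\cdot v=a\cos\theta\,\nabla^2h$, the dimension at a chaotic tracer is strictly between $1$ and $2$ exactly when this quantity has a negative time average along its trajectory.

## 4. Conclusion

We have shown that in a smooth stationary flow on the two-dimensional torus, a positive Lyapunov exponent is enough to force the Kaplan–Yorke formula. The relation observed in [4] thus needs no random stirring and holds for every angle $\theta$.

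We have not proved that solutions of the two-dimensional KS equation remain bounded, nor that $\lambda_1>0$ for a particular $\theta$. These are hypotheses here, supported by the simulations of [4]. The theorem concerns a continuum of particles, takes the long-time limit first, and allows a small fraction of exceptional times. It gives no rate of convergence, so it does not explain the drift reported in [4] near the onset of chaos. A quantitative version would be of interest.
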